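# Maximum likelihood misses the weak recovery threshold in censored block models

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the censored block model, the vertices of a graph form two hidden communities, and noisy comparisons are observed on some of the edges. For exact recovery, maximum likelihood is optimal, and semidefinite and spectral algorithms are known to match it. We study *weak* recovery, where the average number of comparisons per vertex is bounded. We prove that maximum likelihood, with ties broken by random edge priorities, is then strictly suboptimal: on an interval above the information-theoretic threshold, its output is asymptotically uncorrelated with the communities. This holds on the complete graph for all connection probabilities $p\ne q$ in $(0,1)$. It also holds for the minimum bisection in the ordinary stochastic block model, at every average degree $d>1$.

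We prove the same separation on lattices of every dimension $D\ge2$. Equivalently, the $\pm J$ Edwards–Anderson spin glass is *reentrant*: for an interval of disorder strengths it is magnetized at the Nishimori temperature but not at zero temperature. The proof also shows that the minimum-weight matching threshold of the toric code is strictly below its optimal threshold.

## 1 Introduction

Community detection asks for a hidden partition of the vertices of a network. Its standard model is the stochastic block model (SBM); see [1] for a survey. When degrees grow logarithmically, one can hope to recover every label. When they are bounded, one aims for weak recovery, meaning positive correlation with the truth. For two symmetric communities, the threshold for weak recovery is the Kesten–Stigum bound. This was predicted in [8] and proved in [19, 21, 22], and a spectral algorithm attains it [6].

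In the censored stochastic block model (CSBM), the status of a pair of vertices is observed only with some probability. Abbe, Bandeira, Bracher and Singer [2] analyzed exact recovery by the maximum likelihood estimator (MLE). Hajek, Wu and Xu [13] showed that its semidefinite relaxation reaches the same threshold. Dhara, Gaudio, Mossel and Sandon [11] asked which families of algorithms do so, and proved that one eigenvector of the log-likelihood matrix suffices.

In all of this work the MLE is the benchmark, because it maximizes the probability of being exactly right. That argument says nothing about weak recovery, which leads to the question of this paper.

**Question:** Does maximum likelihood achieve weak recovery whenever weak recovery is possible?

The question is difficult because the MLE is a ground state of a spin glass. In the SBM it is the minimum bisection. This fails trivially for average degree $d<2\log2$, when the giant component fits on one side. For large $d$, its width detects sufficiently strong communities [9]. In the dense Gaussian limit, maximum likelihood is predicted to reach the threshold [15].

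On lattices the same question is an old problem in statistical physics. Nishimori [24] showed that the ferromagnetic phase of the $\pm J$ model tolerates the most disorder at the Bayes-optimal temperature. He and Kitatani [25, 16] argued that the phase boundary is vertical below that temperature, which would make ground states optimal too. Simulations suggest otherwise. In two dimensions they give critical noise rates of about $0.109$ at the Nishimori temperature [14] and $0.103$ at zero temperature [27]. These are also the numerical thresholds for optimal and for matching decoding of the toric code [10, 27]. We know of no earlier proof of strict inequality on $\mathbb Z^D$, or for the SBM outside the trivial range.

We answer the question negatively in both settings:

- On sparse random graphs, the MLE fails in a regime where spectral algorithms succeed.
- On lattices of every dimension $D\ge2$, the MLE fails in a regime where a sample from the posterior succeeds.

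The proofs do not compute ground states. We find a piece of local data that the optimizer ignores, erase it, and show that the erasure strictly moves the information-theoretic threshold.

The closest precedent is due to Moitra, Perry and Wein [20], who showed that a monotone adversary acting at degree-two vertices moves the SBM threshold. As they note, this does not show that an algorithm fails on the unmodified model. Our lattice argument follows the strategy of Aizenman and Grimmett [4] for strict inequalities in percolation. Since the posterior is not monotone, their comparison of pivotal edges has to be replaced by a different argument.

## 2 Model and main results

### 2.1 Model description

**Definition 2.1 (CSBM).** Let $H$ be a graph on $n$ vertices, with independent uniform labels $\sigma_i\in\{\pm1\}$. Each edge $ij$ of $H$ is independently *present* with probability $p$ if $\sigma_i=\sigma_j$ and with probability $q$ otherwise. The other edges are *absent*. Each status is revealed independently with probability $\alpha$.

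Exchanging the two statuses if necessary, we assume $0<q<p<1$. A labeling $\tau$ *violates* a revealed edge $ij$ if the edge is present and $\tau_i\ne\tau_j$, or absent and $\tau_i=\tau_j$. The MLE minimizes the total cost of violated edges. A present edge costs $1$, and an absent edge costs $\log\frac{1-q}{1-p}/\log\frac pq$, as in [11].

There are usually many minimizers, so a neutral tie-breaking rule is needed. Otherwise one could set the undetermined labels by running a different algorithm.

**Definition 2.2 (MLE).** Give each revealed edge an independent uniform *priority* in $[0,1]$. Among the labelings of minimum cost, keep those for which the violated edges have least total priority. The estimator $\hat\sigma_{\rm ML}$ is uniform among these.

This amounts to an infinitesimal random perturbation of the costs.

**Objective.** The overlap of an estimator is
$$\mathrm{Ov}(\hat\sigma)=\mathbb E\Big[\Big(\frac1n\sum_i\hat\sigma_i\sigma_i\Big)^2\Big].$$
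The estimator *fails* if $\mathrm{Ov}(\hat\sigma)\to0$, and achieves *weak recovery* otherwise. Let $\hat\sigma_{\rm Post}$ be a sample from the posterior. It achieves weak recovery whenever any estimator does (Section 3).

### 2.2 Failure of maximum likelihood on sparse random graphs

Let $H$ be complete and $\alpha=t/n$, and put
$$t_c(p,q)=\frac{(p+q)(2-p-q)}{(p-q)^2}.$$
Weak recovery is impossible for $t<t_c$ [17], and a spectral algorithm achieves it for $t>t_c$ [26].

**Theorem 2.1.** *For all $0<q<p<1$ there is $\delta>0$ such that $\hat\sigma_{\rm ML}$ fails whenever $t<t_c(p,q)+\delta$.*

In the SBM the labels are again independent and uniform. Two vertices are joined with probability $a/n$ if their labels agree and $b/n$ otherwise, where $a>b>0$. Put
$$d=\frac{a+b}2,\qquad\lambda=\frac{(a-b)^2}{2(a+b)}.$$
Weak recovery is possible for $\lambda>1$. For even $n$, let $\mathrm{bis}(G)$ be the least number of edges cut by a bisection. Let $\hat\sigma_{\rm Bis}$ be a minimum bisection, with ties broken as in Definition 2.2.

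**Theorem 2.2.** *For every $d>1$ there is $\delta>0$ such that the following hold whenever $\lambda<1+\delta$.*

1. *The estimator $\hat\sigma_{\rm Bis}$ fails.*
2. *If $G_0$ is an Erdős–Rényi graph $G(n,d/n)$, then $(\mathrm{bis}(G)-\mathrm{bis}(G_0))/n\to0$ in probability.*

The second statement involves no tie-breaking. It says that communities can be efficiently recoverable and still leave no first-order trace in the bisection width.

### 2.3 Failure of maximum likelihood on lattices

Let $H$ be the torus $(\mathbb Z/L\mathbb Z)^D$. We take symmetric noise, $p=1-q=(1+\theta)/2$, and write $\mathrm{Ov}_\theta$ for the overlap. The next result says that a posterior sample can afford strictly more noise than the MLE.

**Theorem 2.3.** *Fix $D\ge2$, $\alpha\in(0,1]$ and a compact interval $I\subset(0,1)$. There is $\delta>0$ such that, for all large $L$ and all $\theta\in I$,*
$$\mathrm{Ov}_\theta(\hat\sigma_{\rm ML})^2\le 3\,\mathrm{Ov}_{\theta-\delta}(\hat\sigma_{\rm Post}).$$
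*The same holds if $\hat\sigma_{\rm ML}$ is chosen uniformly among all maximizers of the likelihood.*

For $\alpha=1$ this is a statement about the $\pm J$ Edwards–Anderson model. Let the couplings $J_{ij}$ be independent signs with $\mathbb P(J_{ij}=1)=p$. Let $M_L(\beta,p)$ be the mean of $(\frac1n\sum_i\tau_i)^2$ under the Gibbs measure proportional to $\exp(\beta\sum J_{ij}\tau_i\tau_j)$, averaged over $J$. Here $\beta=\infty$ means the uniform measure on ground states. The Nishimori inverse temperature is $\beta_N(p)=\frac12\log\frac p{1-p}$.

**Corollary 2.4 (Reentrance).** *For every $D\ge2$ there are $p_N\in(\frac12,1)$ and $\delta>0$ such that, for all $p\in(p_N,p_N+\delta)$,*
$$\limsup_{L\to\infty}M_L(\beta_N(p),p)>0\qquad\text{and}\qquad\lim_{L\to\infty}M_L(\infty,p)=0.$$

Thus the phase boundary does not run vertically down to zero temperature.

Now let $D=2$. In the toric code, the error is a vector $\xi$ of independent edge signs, each negative with probability $\varepsilon<1/2$. The decoder sees the *syndrome*, which is the list of products of $\xi$ around the unit squares. It returns some $\hat\xi$ with the same syndrome.The decoder succeeds if there is a labeling $\tau$ with $\hat\xi_{ij}\xi_{ij}=\tau_i\tau_j$ on every edge. The matching decoder returns a uniformly random $\hat\xi$ with the fewest negative entries. Let $\varepsilon_{\rm match}$ and $\varepsilon_{\rm opt}$ be the suprema of the rates at which this decoder, respectively some decoder, succeeds with probability tending to one.

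**Theorem 2.5.** $\varepsilon_{\rm match}<\varepsilon_{\rm opt}$.

**Remark 2.1.** The gaps that we prove are very small, and we do not locate the threshold of the MLE. We do not treat temperatures strictly between zero and the Nishimori temperature. Uniform tie-breaking is covered on lattices, but not in Theorem 2.1 or Theorem 2.2(1).

**Organization.** Section 3 collects preliminaries. Section 4 proves Theorems 2.1 and 2.2, and Section 5 proves the lattice results. Each begins with an outline of the argument. The appendices contain the supporting lemmas.

## 3 Notation and preliminaries

For an edge $f=ij$ we write $\tau_f=\tau_i\tau_j$. A *plaquette* is a unit square of the lattice. Let $\Lambda_k=[-k,k]^D\cap\mathbb Z^D$. For a vertex set $K$, let $E(K)$ be the set of edges inside $K$, and let $\partial K$ be the set of outside vertices adjacent to $K$. The set $\partial\Lambda_k$ consists of $2D$ *faces*, and each of its vertices has exactly one neighbor in $\Lambda_k$.

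For a random sign $T$ and data $\mathcal D$, define
$$\Phi(T\mid\mathcal D)=\mathbb E\big[\mathbb E[T\mid\mathcal D]^2\big].$$
Discarding part of $\mathcal D$ lowers $\Phi$ by the mean squared change in the conditional expectation. If $\hat T\in[-1,1]$ is computed from $\mathcal D$ and independent randomness, then Cauchy–Schwarz gives
$$|\mathbb E[\hat TT]|\le\Phi(T\mid\mathcal D)^{1/2}.\tag{3.1}$$
For the full data, $\mathrm{Ov}(\hat\sigma_{\rm Post})=n^{-2}\sum_{u,v}\Phi(\sigma_u\sigma_v\mid\mathcal D)$. Hence every estimator satisfies $\mathrm{Ov}(\hat\sigma)^2\le\mathrm{Ov}(\hat\sigma_{\rm Post})$.

We use the following form of the bound of Evans, Kenyon, Peres and Schulman. It follows from their subadditivity of mutual information and Pinsker's inequality.

**Lemma 3.1 ([12]).** *On a finite tree with root $o$, let $\sigma_o$ be uniform, and let the edge signs $\sigma_f$ be independent of it and of each other, with means $\theta_f$. Let $\Theta_w$ be the product of $\theta_f$ along the path from $o$ to $w$. Then $\Phi(\sigma_o\mid\sigma_W)\le2\sum_{w\in W}\Theta_w^2$ for every vertex set $W$.*

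## 4 Analysis of maximum likelihood on sparse random graphs

We identify small subgraphs in which the optimizer always gives two particular vertices the same label. It therefore cannot tell which of the two an incoming edge is attached to. This choice does affect how much information passes through the subgraph, so forgetting it lowers the effective signal strength.

We treat both models together. A pair $ij$ is revealed with status $\ell$ with probability $d_\ell(1+\theta_\ell\sigma_i\sigma_j)/n$, where $\ell=1$ means present. In the SBM there is one status, with $d_1=d$ and $\theta_1=(a-b)/(a+b)$. In the CSBM,
$$d_1=\frac{t(p+q)}2,\quad\theta_1=\frac{p-q}{p+q},\qquad d_2=t-d_1,\quad\theta_2=-\frac{p-q}{2-p-q}.$$
Put $d=\sum_\ell d_\ell$ and $\lambda=\sum_\ell d_\ell\theta_\ell^2$. In the CSBM, $\lambda=t/t_c$.

We work with the multigraph in which each pair carries independent Poisson numbers of edges, with the above means. On a graph with $m$ edges, the likelihood ratio of the original model to this one is at most $e^{O(m/n)}$. So convergence in probability transfers to the original model. From now on $G$ denotes the multigraph of revealed edges, with statuses and priorities.

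### 4.1 What the optimizer ignores

Call an edge *light* if it is present and has priority at most $1/3$.

**Definition 4.1.** A *switch* is a triple $(i,j,k)$ of distinct vertices that is touched by exactly four edges:

- a present edge $ij$ with priority in $(2/3,1]$;
- a present edge $ik$ with priority in $(1/3,2/3]$;
- two light edges from $\{i,j\}$ to vertices outside the triple, not both at $j$.

Its *state* is the pair of endpoints of the two light edges, listed in order of priority. The state is $(i,i)$, $(i,j)$ or $(j,i)$.

Each switch is a connected component of the graph of non-light edges, so distinct switches are disjoint. Changing a state neither creates nor destroys switches.

**Lemma 4.1.** *The set of labelings from which $\hat\sigma_{\rm ML}$ is drawn does not depend on the states of the switches. If $G$ has at least three isolated vertices, the same is true for $\hat\sigma_{\rm Bis}$ and for $\mathrm{bis}(G)$.*

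*Proof.* Compare labelings first by cost and then by total violated priority. It suffices to show that every optimal $\tau$ has $\tau_i=\tau_j$ at every switch, because on such labelings neither quantity depends on the states.

Suppose that $\tau_i\ne\tau_j$. Let *move 1* give $j$ the label of $i$. It repairs $ij$ and breaks at most one light edge, so it is a strict improvement. This proves the claim for $\hat\sigma_{\rm ML}$.

For bisections we must also preserve balance. If the state is $(i,i)$ and $\tau_k=\tau_i$, exchange the labels of $j$ and $k$. This preserves balance and is a strict improvement.

In every other case, let *move 2* give $i$ and $k$ the label of $j$. In state $(i,i)$ it repairs $ij$ and $ik$ and breaks at most two light edges. In the other states it repairs $ij$ and breaks at most one light edge. So move 2 is also a strict improvement.

Move 1 sends one vertex to the side of $i$, and move 2 sends one or two vertices to the side of $j$. Two of the isolated vertices lie on a common side. Make the move toward that side, and restore balance at no cost by sending one or two isolated vertices across. This contradicts optimality. ∎

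### 4.2 Impossibility of recovery without the states

For vertices $u\ne v$, let $\mathcal D_{uv}$ be obtained from $G$ by forgetting the states of all switches that contain neither $u$ nor $v$. Define
$$\mu=\frac{d_1\theta_1^2}3,\qquad\gamma=\frac23\Big(\frac{d_1}3\Big)^3e^{-3d}\,\theta_1^2(1-\theta_1)^2.$$

**Proposition 4.2.** *If*
$$\lambda<1+\frac{\mu\gamma}{1+\gamma},\tag{4.1}$$
*then $\Phi(\sigma_u\sigma_v\mid\mathcal D_{uv})\to0$.*

*Proof.* Relative to the model with all $\theta_\ell=0$, the graph has density
$$\exp\Big(-\frac\kappa n\sum_{i<j}\sigma_i\sigma_j\Big)\prod_{f\in G}(1+\theta_f\sigma_f),\qquad\kappa=\sum_\ell d_\ell\theta_\ell.\tag{4.2}$$
In that reference model, the forgotten states are independent and uniform given $\mathcal D_{uv}$. Hence the joint posterior of the labels and the states is proportional to (4.2).

Fix $R$. Contract every forgotten switch to a point, and let $N$ be the set of vertices at distance less than $R$ from $u$ in the contracted graph. This set is determined by $\mathcal D_{uv}$. Reveal all labels and states outside $N$, which can only increase $\Phi$.

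With probability $1-o(1)$, we have $v\notin N$ and $|N|\le\log n$, the edges touching $N$ form a tree, and the revealed labels sum to at most $n^{2/3}$ in absolute value. The exponential in (4.2) is then constant over the unknown labels, up to a factor $1+o(1)$.

Sum out the three labels of a switch whose light edges lead to labels $x$ and $x'$. Up to a common constant, the result is $1+\theta_1^2xx'$ in state $(i,i)$ and $1+\theta_1^3xx'$ in the other two states. After averaging over the state, the switch therefore acts as one edge, placed between its two light edges, with parameter
$$\bar\theta=\frac{1+2\theta_1}3.$$

The neighborhood of $u$ converges in law to a Galton–Watson tree with $\mathrm{Poisson}(d_\ell)$ children of status $\ell$. Its edges have independent priorities, and its labels follow the model of Lemma 3.1.

For a vertex $w$ of this tree, let $\Theta_w$ be the product of the $\theta_f$ along the path from the root, with one modification. Whenever the path enters a switch by one light edge and leaves by the other, the interior of the switch contributes $\bar\theta$ in place of $1$ or $\theta_1$. The vertices adjacent to $N$ have depth at least $R$, so Lemma 3.1 gives
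$$\limsup_{n\to\infty}\Phi(\sigma_u\sigma_v\mid\mathcal D_{uv})\le2\,\mathbb E\sum_{w:\ \mathrm{depth}(w)\ge R}\Theta_w^2.$$
It remains to show that $\mathbb E\sum_w\Theta_w^2<\infty$.

Cut the tree at its light edges into *clusters*, and weight each path by $\prod\theta_f^2$. The light edges contribute $\mu$ to $\lambda$, and (4.1) implies $\lambda-\mu<1$. So the paths that start at the top of a cluster and stay inside it have expected total weight $1/(1-\lambda+\mu)$. The paths that end by leaving it through a light edge have expected total weight
$$m=\frac\mu{1-\lambda+\mu}.$$

A cluster entered by a light edge can be a switch in three ways: the path enters and leaves at $i$ and $i$, at $i$ and $j$, or at $j$ and $i$. Each has probability $(d_1/3)^3e^{-3d}$. The modification therefore lowers $m$ by
$$\Big(\frac{d_1}3\Big)^3e^{-3d}\,\theta_1^2\big(1+2\theta_1^2-3\bar\theta^2\big)=\gamma.$$
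The subtrees below distinct light edges are independent copies of the tree. Hence
$$\mathbb E\sum_w\Theta_w^2=\frac1{1-\lambda+\mu}\Big(1+m\sum_{k\ge0}(m-\gamma)^k\Big).$$
This is finite when $m-\gamma<1$, which is condition (4.1). ∎

### 4.3 Failure of the estimators

*Proof of Theorems 2.1 and 2.2.* Since $0<\theta_1<1$, we have $\mu\gamma>0$. So (4.1) holds for all $0<\lambda\le1$. By continuity it also holds on an interval above $1$, as $t$ varies with $p,q$ fixed, or as $\theta_1$ varies with $d$ fixed.

With probability $1-o(1)$ there are at least five isolated vertices. By Lemma 4.1, either estimator can then be computed from $\mathcal D_{uv}$ and independent randomness. Proposition 4.2 and (3.1) give $\mathbb E[\hat\sigma_u\hat\sigma_v\sigma_u\sigma_v]\to0$. By exchangeability, the overlap tends to zero.

For the bisection width, differentiate the Poisson rates:
$$\frac{\partial}{\partial\theta_1}\mathbb E[\mathrm{bis}(G)]=\frac dn\sum_{u<v}\mathbb E\big[\sigma_u\sigma_v\big(\mathrm{bis}(G+uv)-\mathrm{bis}(G)\big)\big].$$
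The increment lies in $\{0,1\}$. Switches that avoid $u$ and $v$ remain switches in $G+uv$. So when $G$ has at least five isolated vertices, Lemma 4.1 shows that the increment is a function of $\mathcal D_{uv}$.

The derivative is thus $o(n)$ at every value of $\theta_1$ that satisfies (4.1), and it is $O(n)$ uniformly. Integrating from $\theta_1=0$ shows that the two expected widths differ by $o(n)$.

Finally, adding an edge changes the width by at most one. Changing one label changes its conditional mean given $\sigma$ by $O(1)$. The Efron–Stein inequality therefore gives variance $O(n)$. ∎

## 5 Analysis of maximum likelihood on lattices

We construct a finite pattern of observations, the *shield*, that forces every ground state to give equal labels to the ends of a central edge. The MLE then ignores the observation on that edge. The main step is to show that this observation carries at least a fixed fraction of the influence of all nearby data. Erasing it therefore costs as much as a uniform increase in noise.

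Write $Y_f=1,-1,0$ for present, absent and censored edges. The alphabet is $\mathcal Y=\{\pm1\}$ if $\alpha=1$, and $\mathcal Y=\{0,\pm1\}$ otherwise. The posterior is proportional to $\prod_f(1+\theta Y_f\tau_f)$.

Throughout, $\theta$ lies in a compact interval $I'\subset(0,1)$ that contains $I$ in its interior. Constants $c,C>0$ depend only on $D$, $\alpha$ and $I'$.

### 5.1 Supporting lemmas

Let $r$ be a large integer depending only on $D$, and put $\rho=2r$.

**Definition 5.1.** The *shield* is the following assignment to the edges touching $\Lambda_\rho$. An edge from $x\in\Lambda_r$ to $\partial\Lambda_r$ receives $(-1)^{x_1+\dots+x_D}$. Every other edge receives $+1$. A *central edge* is one of the $2D$ edges at the origin.

The shield is invariant under the symmetries of the cube. The next three lemmas are proved in Appendix A. The first is an analogue, for unit couplings, of the super-satisfied bonds of Newman and Stein [23].

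**Lemma 5.1.** *Let $e$ be central. Suppose that $Y$ agrees with the shield except that $Y_e$ is arbitrary. If the number of edges violated by $\tau$ cannot be reduced by changing labels in $\Lambda_\rho$, then $\tau_e=1$.*

At positive temperature, by contrast, the central edge is sensitive to the labels outside the shield.

**Lemma 5.2.** *Consider the measure proportional to $\prod_f(1+\theta Y_f\tau_f)$, with $Y$ equal to the shield. For each face of $\partial\Lambda_\rho$ there are a central edge $e$, a vertex $y$ in that face, and a labeling of $\partial\Lambda_\rho$, such that flipping $\tau_y$ changes $\mathbb E[\tau_e\mid\tau_{\partial\Lambda_\rho}]$ by at least $c$.*

Following Catlin [7], call a vertex set $K$ *collapsible* if, for every $S\subseteq K$ of even size, some connected spanning subgraph of $(K,E(K))$ has $S$ as its set of odd-degree vertices.

**Lemma 5.3.** *Let $K\subset\mathbb Z^D$ be a finite union of boxes with at least six vertices on each side. Suppose that the boxes can be listed so that each one after the first shares a plaquette with an earlier one. Then $K$ is collapsible.*

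### 5.2 The influence of a shielded edge

Let $B=\Lambda_{\rho+8}$ and $B^+=\Lambda_{\rho+9}$. Let $w$ and $g$ be functions of the labels on $B^+\setminus B$. Assume that both are invariant under a global flip and that $c\le w\le C$. In the application, $w$ summarizes the data outside $B^+$, and $g$ is the conditional mean of the quantity being estimated.

For $Y\in\mathcal Y^{E(B^+)}$, define
$$\mathbb P_Y(\tau)=\frac{w(\tau)}{Z_Y}\prod_{f\in E(B^+)}(1+\theta Y_f\tau_f).$$
Every labeling of $B^+$ has probability at least $c$. Set
$$\epsilon=\max|\mathrm{Cov}_Y(g,\tau_e)|,$$
where the maximum is over central edges $e$ and over all $Y$ that agree with the shield.

**Proposition 5.4.** *For every $Y\in\mathcal Y^{E(B^+)}$, any two values of the function $\mathbb E_Y[g\mid\tau_B]$ differ by at most $C\epsilon$.*

*Proof.* **Step 1: conditioning on a collapsible set.** Let $K\subseteq B\setminus\Lambda_\rho$ be collapsible, and let $Y$ agree with the shield. We claim that for every central edge $e$ and every labeling $\zeta$ of $K$,
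$$|\mathrm{Cov}_Y(g,\tau_e\mid\tau_K=\zeta)|\le C\epsilon.\tag{5.1}$$

Start from the identity
$$Z_Y^2\,\mathrm{Cov}_Y(g,\tau_e)=\sum_{\tau,\tau'}w(\tau)w(\tau')g(\tau)(\tau_e-\tau'_e)\prod_f(1+\theta Y_f\tau_f)(1+\theta Y_f\tau'_f).$$
The left side is $O(\epsilon)$ for every choice of signs on $E(K)$, since these edges are not part of the shield.

Given an even set $S\subseteq K$, choose a connected spanning subgraph $H_S$ whose odd-degree set is $S$. Multiply the identity by $\prod_{f\in H_S}Y_f$, and average over uniform signs on $E(K)$. An edge of $H_S$ then contributes $\theta(\tau_f+\tau'_f)$. Any other edge of $E(K)$ contributes $1+\theta^2\tau_f\tau'_f$.

Since $H_S$ is connected and spanning, only terms with $\tau'_K=\pm\tau_K$ survive. By flip invariance, the two signs contribute equally. The average is therefore
$$2(2\theta)^{|H_S|}(1+\theta^2)^{|E(K)|-|H_S|}\sum_\zeta\Omega(\zeta)\prod_{i\in S}\zeta_i,$$
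where
$$\Omega(\zeta)=Z(\zeta)^2\,\mathrm{Cov}_Y(g,\tau_e\mid\tau_K=\zeta).$$
Here $Z(\zeta)\ge c$ is the partition function with $\tau_K=\zeta$ and with the factors on $E(K)$ omitted.

So every even Fourier coefficient of $\Omega$ is $O(\epsilon)$. The odd coefficients vanish by flip invariance. This proves (5.1).

**Step 2: one vertex of each face.** Fix a face $F$ of $\partial B$, say the one in the positive first coordinate direction. Take $e$ and $y$ from Lemma 5.2 for the same direction. Let $\Gamma$ be the straight segment from $y$ to the surface of $B$, and let $x\in F$ be the next vertex on its line. Put
$$K=B\setminus(\Lambda_\rho\cup\Gamma).$$
This set is the union of the following boxes in $B$, where $k$ ranges over $2,\dots,D$:
$$\{z_1<-\rho\},\qquad\{\pm z_k>\rho\},\qquad\{z_1>\rho,\ \pm(z_k-y_k)>0\}.$$
By Lemma 5.3 it is collapsible.

Let $Y$ agree with the shield and equal $+1$ along the segment from $y$ to $x$. Let $\zeta$ agree on $\partial\Lambda_\rho\setminus\{y\}$ with the labeling from Lemma 5.2.

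Given $\tau_K=\zeta$, the vertex $x$ separates $\Lambda_\rho\cup\Gamma$ from the rest of $B^+\setminus B$. Hence
$$\mathrm{Cov}_Y(g,\tau_e\mid\tau_K=\zeta)=\pi(1-\pi)\,\Delta g\,\Delta\tau_e.$$
Here $\pi$ is the conditional probability that $\tau_x=1$, and $\Delta$ denotes the difference between the conditional means given $\tau_x=1$ and given $\tau_x=-1$.

The labels along the segment form a Markov chain. So $\Delta\tau_e$ is the difference in Lemma 5.2, multiplied by one factor for each edge of the segment. Each factor is at least $c$. Thus $|\Delta\tau_e|\ge c$, and (5.1) gives
$$\big|\mathbb E_Y[g\mid\tau_B,\tau_x=1]-\mathbb E_Y[g\mid\tau_B,\tau_x=-1]\big|\le C\epsilon.\tag{5.2}$$
The left side depends on none of the edge values or labels that we prescribed. So (5.2) holds for all $Y$ and all $\tau_B$.

**Step 3: the whole face.** List $F$ as $x_1=x,x_2,\dots,x_m$, so that each vertex after the first is adjacent to an earlier one. Put
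$$R_k=\mathbb E_Y[g\mid\tau_B,\tau_{x_1},\dots,\tau_{x_k}].$$
We prove by induction that $|R_k-R_0|\le C\epsilon$, for all $Y$ and all labels. The case $k=1$ follows from (5.2).

Let $z=x_{k+1}$. It has a neighbor $b\in B$ and a neighbor $x_j$ with $j\le k$. Let $R^\pm$ be the values of $R_{k+1}$ when $\tau_z=\pm1$. These do not depend on $Y_{zb}$ or $Y_{zx_j}$. So we may choose these two signs to make
$$(Y_{zb}\tau_b,\ Y_{zx_j}\tau_{x_j})=(+,+).$$
Now make three changes.

1. Flip $\tau_{x_j}$. The pair becomes $(+,-)$, and $R_k$ changes by $O(\epsilon)$ by the induction hypothesis.
2. Flip both $Y_{zb}$ and $Y_{zx_j}$. The pair becomes $(-,+)$. The two factors cancel before and after this change, so $R_k$ is unchanged.
3. Flip $\tau_{x_j}$ back. The pair becomes $(-,-)$, and $R_k$ again changes by $O(\epsilon)$.

The net effect is to divide the conditional odds of $\tau_z=1$ by $\big(\frac{1+\theta}{1-\theta}\big)^4$, leaving $R^\pm$ unchanged. We have $R_k=\pi R^++(1-\pi)R^-$, where $\pi$ is now the conditional probability that $\tau_z=1$, and $\pi$ has moved by at least $c$. Hence $|R^+-R^-|\le C\epsilon$. This completes the induction, whose length is bounded.

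**Step 4: conclusion.** The function $R_m$ does not depend on the values of $Y$ on the edges from $B$ to $F$. So changing those values changes $R_0$ by $O(\epsilon)$. The same holds for each of the $2D$ faces.

Finally, $R_0$ depends on $\tau_B$ only through the products $Y_{bz}\tau_b$, with $b\in B$ and $z\in\partial B$. A change of $\tau_B$ is therefore equivalent to a change of $Y$ on these edges. ∎

### 5.3 Comparing the thresholds

*Proof of Theorem 2.3.* Fix vertices $u,v$, and put $T=\sigma_u\sigma_v$.

Choose a subset of $\mathbb Z/L\mathbb Z$ whose consecutive gaps are $2\rho+12$ or $2\rho+13$. Call the points of its $D$-th power *centers*. The boxes $B_z=z+B$ around the centers cover all edges. The box $B_z^+$ contains no edge touching $z'+\Lambda_\rho$ for any other center $z'$.

Partition the edges into *blocks* $E_z\subseteq E(B_z)$, so that $E_z$ contains all edges touching $z+\Lambda_\rho$. A center is *exceptional* if $B_z^+$ contains $u$ or $v$. There are at most $C$ such centers.

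Mark each non-exceptional center independently with probability $s$, and let it choose one of its $2D$ edges $e$ uniformly. If the data around a marked center agree with the shield except possibly at $e$, erase $Y_e$. Let $\mathcal D$ consist of the marks, the chosen edges and the remaining data. Write
$$\Phi(\theta,s)=\Phi(T\mid\mathcal D).$$
Each erasure is decided by data that remain visible. So the posterior given $\mathcal D$ is obtained by omitting the factors of the erased edges.

By Lemma 5.1, every maximizer of the full likelihood has $\tau_e=1$ on all erased edges. On such labelings, the erased edges contribute a constant to the cost and to the violated priority. Thus the MLE can be simulated from $\mathcal D$, under either tie-breaking rule.

Give each block its own parameters $\theta_z$ and $s_z$. We bound the partial derivatives at points where these all equal $\theta$ and $s$.

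For a non-exceptional $z$, condition on the part of $\mathcal D$ outside $E(B_z^+)$, and sum out the labels outside $B_z^+$. We obtain the setting of Section 5.2, with $g$ the conditional mean of $T$ given the labels in $B_z^+$. Flipping one label changes the outside factors by a bounded ratio, so $w$ can be normalized as required. Let $\epsilon_z$ be the resulting value of $\epsilon$.

*The derivative in $s_z$.* The quantity $-\partial_{s_z}\Phi$ is the mean squared change in the conditional mean of $T$ caused by marking $z$.

Let $(Y,e)$ attain the maximum that defines $\epsilon_z$, and let $Y^e$ be $Y$ with the sign at $e$ reversed. Each of these two patterns has conditional probability at least $c$, and erasing $e$ makes them indistinguishable. Moreover,
$$\mathbb E_{Y^e}[g]-\mathbb E_Y[g]=\frac{\mathrm{Cov}_Y(g,\psi)}{\mathbb E_Y[\psi]},\qquad\psi=\frac{1+\theta^2-2\theta\tau_e}{1-\theta^2}.$$
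So the two conditional means differ by at least $c\epsilon_z$. Therefore
$$-\partial_{s_z}\Phi\ge c\,\mathbb E[\epsilon_z^2].\tag{5.3}$$

*The derivative in $\theta_z$.* Condition on all marks and chosen edges, and on the outputs of the other blocks. Write $\langle\cdot\rangle$ for the resulting posterior, which does not depend on $\theta_z$.

Let $W_o(\sigma)$ be the probability that block $z$ has output $o$. For each possible $o$, this is a function of $\sigma_{B_z}$ that is at least $c$ and has bounded derivative in $\theta_z$. We have
$$\Phi=\mathbb E\sum_o\frac{\langle TW_o\rangle^2}{\langle W_o\rangle}=\mathbb E\Big[\langle T\rangle^2+\sum_o\frac{\mathrm{Cov}(T,W_o)^2}{\langle W_o\rangle}\Big].\tag{5.4}$$

If $z$ is not exceptional, Proposition 5.4 gives $|\mathrm{Cov}(T,h)|\le C\epsilon_z\|h\|_\infty$ for every function $h$ of $\sigma_{B_z}$. Apply this to $W_o$ and to its derivative, in the second expression of (5.4). We get
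$$|\partial_{\theta_z}\Phi|\le C\,\mathbb E[\epsilon_z^2].\tag{5.5}$$

If $z$ is exceptional, nothing in its block is erased. The derivative of a factor $1+\theta y\sigma_f$ is a bounded linear combination of $1+\theta\sigma_f$ and $1-\theta\sigma_f$. So $\partial_{\theta_z}W_o$ is a bounded linear combination of the functions $W_{o'}$. The first expression of (5.4) then gives
$$|\partial_{\theta_z}\Phi|\le C\,\mathbb E\sum_o\langle TW_o\rangle^2\le C\Phi.\tag{5.6}$$

*Integration.* Summing (5.3), (5.5) and (5.6) over the centers yields
$$\partial_\theta\Phi\le C_1(\Phi-\partial_s\Phi),$$
with $C_1$ independent of $L$, $u$ and $v$. Put $\delta=1/C_1$, enlarging $C_1$ so that $I-\delta\subset I'$. Then
$$\frac{d}{ds}\Phi(\theta-\delta+s\delta,\,s)\le\Phi(\theta-\delta+s\delta,\,s),$$
and so $\Phi(\theta,1)\le3\,\Phi(\theta-\delta,0)$. By (3.1) and Jensen's inequality,
$$\mathrm{Ov}_\theta(\hat\sigma_{\rm ML})^2\le\frac1{n^2}\sum_{u,v}\Phi_{uv}(\theta,1)\le3\,\mathrm{Ov}_{\theta-\delta}(\hat\sigma_{\rm Post}),$$
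where the subscript records the pair $u,v$. ∎

*Proof of Corollary 2.4.* Take $\alpha=1$. The variables $J_f=Y_f\sigma_f$ are independent, and equal $1$ with probability $p$. Under the change of labels $\tau_i\mapsto\tau_i\sigma_i$, the posterior becomes the Gibbs measure at $\beta_N(p)$. The uniformly chosen MLE becomes a uniform ground state. So the two overlaps are $M_L(\beta_N(p),p)$ and $M_L(\infty,p)$.

The posterior overlap is nondecreasing in $\theta$, since noisier data can be simulated. Let $\theta_c$ be its threshold, which lies in $(0,1)$ by Appendix B. Apply Theorem 2.3 with $I$ a neighborhood of $\theta_c$, and set $p_N=(1+\theta_c)/2$. ∎

*Proof of Theorem 2.5.* Put $\theta=1-2\varepsilon$. Call a vector of edge signs *flat* if its syndrome is trivial. Let $\eta$ be a uniform flat vector, and set $Y=\eta\xi$. Let $T_1,T_2$ be the products of $\eta$ along the two basic cycles of the torus.

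Given $\xi$, the vector $Y$ is uniform among the vectors with the same syndrome. So $Y$ can be simulated by the decoder. A flat guess $\hat\eta$ gives the correction $\hat\xi=Y\hat\eta$, which succeeds exactly when $\hat\eta$ has the correct values of $T_1$ and $T_2$. The matching decoder corresponds to a uniformly chosen flat vector nearest to $Y$.

We can write $\eta_f=\sigma_f$, with an extra factor $T_k$ on the edges that cross the $k$-th of two fixed seams. The variables $\sigma,T_1,T_2$ are independent and uniform. For any given center $z$, the seams can be placed outside $B_z^+$.

The proof of Theorem 2.3 therefore applies with $T=T_k$ and with no exceptional centers. The term (5.6) is then absent, and we obtain
$$\Phi(\theta,1)\le\Phi(\theta-\delta,0).$$
By Lemma 5.1, the set of nearest flat vectors is determined by $\mathcal D$. If matching succeeds with probability tending to one at $\theta$, then (3.1) gives $\Phi(\theta,1)\to1$ for both $T_1$ and $T_2$. Hence both can be recovered from the full data at $\theta-\delta$.

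We have $\varepsilon_{\rm match}>0$ by [10], and $\varepsilon_{\rm opt}<1/2$ by Appendix B. So $\delta$ can be chosen uniformly near the matching threshold, and $\varepsilon_{\rm opt}\ge\varepsilon_{\rm match}+\delta/2$. ∎

## A Supporting results for the lattice analysis

*Proof of Lemma 5.1.* Asymptotic notation in this proof refers to $r\to\infty$. We first show that $\tau$ violates $o(r^{D-1})$ edges inside $\Lambda_{r-1}$.

Setting all labels in $\Lambda_\rho$ to $+1$ violates $O(r^{D-1})$ of the edges touching $\Lambda_\rho$. So $\tau$ also violates $O(r^{D-1})$ of them.

Let $F_j$ be the set of points with one coordinate equal to $\pm(r+j)$ and all others in $[-r,r]$. Let $n_j$ be the number of violated edges inside $F_j$. Since $\sum_{j\le\sqrt r}1/j\ge\frac12\log r$, some $j\le\sqrt r$ satisfies
$$jn_j=O(r^{D-1}/\log r).$$

Modify $\tau$ by copying its labels on $F_j$ straight inward onto $F_1,\dots,F_{j-1}$, and by making it constant on $\Lambda_r$. Choose the constant so that at most half of the $N$ edges leaving $\Lambda_r$ are violated.

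Let $\mathcal E$ consist of the edges touching $\Lambda_r\cup F_1\cup\dots\cup F_{j-1}$, together with $E(F_j)$. The number of edges of $\mathcal E$ violated by the modified labeling is at most
$$N/2+jn_j+O(jr^{D-2})=N/2+o(r^{D-1}).$$
No other edge is affected, so the same bound holds for $\tau$.

On each side of $\Lambda_r$, discard the rim and group the remaining vertices into adjacent pairs, leaving $O(r^{D-2})$ unpaired. Each pair forms a plaquette with its two outer neighbors. This gives $N/2-O(r^{D-2})$ edge-disjoint plaquettes, whose edges lie in $\mathcal E\setminus E(\Lambda_{r-1})$.

The product of $Y$ around each of these plaquettes is $-1$, so each contains a violated edge. Hence only $o(r^{D-1})$ violated edges lie inside $\Lambda_{r-1}$.

Now suppose that $\tau_e=-1$. Fix a sign, let $A_k$ be the set of vertices of $\Lambda_k$ with that label, and put $V_k=|A_k|$. Both signs occur in $\Lambda_1$, so $V_1\ge1$.

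For $1\le k<r$, let $P_k$ be the number of edges with exactly one endpoint in $A_k$. Flipping $A_k$ is no improvement, so at most half of these edges are violated. Those inside $\Lambda_k$ are all violated, except possibly $e$. At most $D(V_k-V_{k-1})$ of them leave $\Lambda_k$. With the isoperimetric inequality in $\mathbb Z^D$, this gives
$$2D\,V_k^{1-1/D}\le P_k\le2D(V_k-V_{k-1})+2.$$
Thus $V_k-V_{k-1}\ge\frac12V_k^{1-1/D}$. By concavity, $V_k^{1/D}-V_{k-1}^{1/D}\ge1/(2D)$.

Each sign therefore occupies at least $cr^D$ vertices of $\Lambda_{r-1}$. By the edge-isoperimetric inequality in a box [5], at least $c'r^{D-1}$ edges of $\Lambda_{r-1}$ join opposite labels. All but at most one of them are violated. For large $r$ this contradicts the first part of the proof. ∎

*Proof of Lemma 5.2.* Fix a central edge $e=\{0,x\}$, and put $\phi_k=\mathbb E[\tau_e\mid\tau_{\Lambda_k^c}]$. Suppose that $\phi_k$ equals a constant $h$ for some $k\ge1$. Then, for every labeling of $\partial\Lambda_k$,
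$$\sum_{\tau_{\Lambda_k}}(\tau_e-h)\prod_{f\in E(\Lambda_k)}(1+\theta Y_f\tau_f)\prod_{y\in\partial\Lambda_k}(1+\theta Y_{yy'}\tau_y\tau_{y'})=0,$$
where $y'$ is the unique neighbor of $y$ in $\Lambda_k$.

As the labels $\tau_y$ vary, the last product spans all functions of the labels on $\Lambda_k\setminus\Lambda_{k-1}$. Hence $\phi_{k-1}$ also equals $h$. But
$$\phi_0=\tau_x\tanh\Big(\operatorname{artanh}(\theta)\sum_{y\sim0}\tau_y\Big)$$
is not constant. So $\phi_\rho$ is not constant, and some single flip changes it.

The largest such change is a positive continuous function of $\theta$, so it is bounded below on $I'$. The symmetries of the shield carry the flipped vertex to any prescribed face. ∎

*Proof of Lemma 5.3.* We first show that a planar square with $6\times6$ vertices is collapsible. Given an even set $S$, start with any edge set $H$ whose odd-degree set is $S$. Toggling the four edges of a plaquette preserves this property.

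Let $P$ be the central one of the $25$ plaquettes, and let $P_1,P_2,P_3$ be three of its neighbors. The other $22$ plaquettes form a connected set. So we can order all the plaquettes with $P_1,P_2,P_3$ first and $P$ last, in such a way that each one except $P$ is adjacent to a later one. This is the ordering device from Lovász's proof of Brooks' theorem [18].

Call an edge of a plaquette *closed* if its other side is the outer face or an earlier plaquette. Process the plaquettes in order.

- Each $P_i$ has no closed edges. Toggle it if necessary so that the edge it shares with $P$ lies in $H$.
- Each later plaquette except $P$ has at most three closed edges. Toggle it if necessary so that at most one of them is missing from $H$.
- Leave $P$ unchanged. At most one of its edges is missing.

Closed edges are never altered later. So each plaquette has at most one missing edge that borders an earlier face. The missing edges therefore form a forest in the planar dual, and $H$ is connected and spanning.

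Next, let $K$ be collapsible, and add a plaquette that shares an edge with $K$. If it adds one vertex, attach that vertex by one or two of its plaquette edges, according to the required parity.

If it adds two vertices, they are the interior of a three-edge path with both ends in $K$. The four subsets of this path with at least two edges all attach both new vertices, and they realize all four pairs of parities.

In either case, the remaining parity requirements form an even subset of $K$, and collapsibility of $K$ meets them. So the enlarged set is collapsible. The union in the lemma can be built from one $6\times6$ square by such additions. ∎

## B The lattice thresholds are nontrivial

These arguments are standard; see [3, 10]. Take $\alpha=1$.

The data can be generated by copying the true edge sign with probability $\theta$, and otherwise tossing a fair coin. Even if the set of copied edges is known, $\sigma_u\sigma_v$ is uniform unless those edges connect $u$ to $v$. For $\theta<1/(2D)$, the expected size of a component of copied edges is bounded. So weak recovery is impossible.

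In the toric code, the same range of $\theta$ gives no noncontractible cycle of copied edges, with probability tending to one. In that case $T_1$ is uniform given the data. Hence $\varepsilon_{\rm opt}<1/2$.

For the other direction, suppose that $u,v$ lie in a coordinate plane. Compute the MLE from the data in a planar $L\times L$ box containing them. If it gets $\sigma_u\sigma_v$ wrong, then it is wrong on every edge of some minimal edge cut separating $u$ from $v$. By optimality, at least half of the observations on that cut are wrong.

There are at most $C^k$ such cuts of size $k$, for an absolute constant $C$. So the error probability is at most
$$\sum_{k\ge1}C^k(1-\theta^2)^{k/2},$$
which tends to zero as $\theta\to1$. Any two vertices of the torus are joined by at most $D$ steps along coordinate lines. For $\theta$ close to $1$, every product $\sigma_u\sigma_v$ can therefore be guessed with probability at least $3/4$. By (3.1), $\mathrm{Ov}(\hat\sigma_{\rm Post})\ge1/4$. Hence $0<\theta_c<1$.
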